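\documentclass[reqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.12in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Decay of spin correlations in the Hamiltonian XY model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that, under the deterministic dynamics of the infinite XY rotor lattice at any positive temperature, spin correlations decay exponentially in time in dimension one, and algebraically after time averaging in dimension two. For the chain we also prove that the dynamic structure factor converges to its spin-wave form at low temperature.
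\end{abstract}

\section{Introduction}

A rotor lattice has an angle $\theta_x\in\T=\R/2\pi\Z$ and a momentum $p_x\in\R$ at each site $x\in\Z^d$. It moves according to the formal Hamiltonian
\begin{equation}\label{eq:H}
 H=\sum_x\frac{p_x^2}{2}+\sum_{e=(x,y)}V_e(\theta_y-\theta_x),
\end{equation}
where each nearest-neighbor edge $e$ appears once, with a fixed orientation. We assume that $V_e\in C^2(\T)$ and $|V_e''|\leq1$. Any other uniform bound reduces to this one by a change of units. The \textbf{XY model} is the case $V_e=-\cos$. We draw the initial condition from a Gibbs state $\mu$ at inverse temperature $\beta\in(0,\infty)$ and study the \textbf{spin correlations}
\[
 C_{x,y}(t):=\E\bigl[S_x(t)\overline{S_y(0)}\bigr],\qquad S_x(t):=e^{i\theta_x(t)}.
\]
The initial condition is the only source of randomness.

At $t=0$, the correlations of the XY model are well understood. They decay exponentially in $|x-y|$ when $d=1$. When $d=2$, there is no long-range order \cite{Mermin}. McBryan and Spencer \cite{MS} proved a power-law upper bound, and Fr\"ohlich and Spencer \cite{FS} proved a power-law lower bound at low temperature. When $d\geq3$, there is long-range order at low temperature \cite{FSS}.

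The same three behaviors are expected in time. The spin-wave theory of Nelson and Fisher \cite{NF}, in which the cosine is replaced by a parabola, predicts that for large $\beta$
\begin{equation}\label{eq:NF}
 C_{x,0}(t)\approx\exp\Bigl(-\frac{\max(|x|,|t|)}{2\beta}\Bigr)\quad(d=1),
 \qquad
 C_{0,0}(t)\approx|t|^{-1/(2\pi\beta)}\quad(d=2).
\end{equation}
Harmonic lattices can be analyzed exactly \cite{LL}, but the harmonic approximation gives no control as $t\to\infty$ at a fixed temperature. For anharmonic lattices, rigorous work covers the existence of the dynamics \cite{LLL}, the speed of propagation \cite{MPPT}, slow energy transport at weak coupling \cite{DH}, and the conservation of specific energy and entropy \cite{PR}. The ergodicity of the XY flow is an open problem. To our knowledge, it was not known at any positive temperature that $C_{0,0}(t)$ tends to zero, even on average in $t$. We prove that it does, at rates of the predicted form.

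\begin{theorem}\label{thm:main}
Let $\beta\in(0,\infty)$, and let $\mu$ be any Gibbs state for \eqref{eq:H}.
\begin{enumerate}
\item[(a)] If $d=1$, then for all $x,y\in\Z$ and $t\in\R$,
\[
 |C_{x,y}(t)|\leq8e^{-|t|/\tau},\qquad\tau:=12\max(2\beta,\sqrt\beta).
\]
\item[(b)] If $d=2$, then for all $x\in\Z^2$, $t_0\in\R$ and $t>0$,
\[
 \frac1t\int_{t_0}^{t_0+t}|C_{x,x}(u)|^2\,du\leq56\,t^{-\gamma},\qquad\gamma:=10^{-5}\min(1,1/\beta).
\]
For each $\alpha\in(0,1)$ there are $A_\alpha,\beta_\alpha>0$ such that, when $\beta\leq\beta_\alpha$, the right side may be replaced by $A_\alpha t^{-\alpha}$.
\end{enumerate}
\end{theorem}

The potentials may vary from edge to edge, so the theorem also applies to disordered and frustrated lattices. For the XY model we have the following complement. Its first part proves the one-dimensional prediction in \eqref{eq:NF}, including the constant.

\begin{theorem}\label{thm:low}
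Let $V_e=-\cos$ for every $e$.
\begin{enumerate}
\item[(a)] Let $d=1$ and $D(x,t):=C_{x,0}(t)-e^{-\max(|x|,|t|)/(2\beta)}$. As $\beta\to\infty$,
\[
 \sup_{x,t}|D(x,t)|\longrightarrow0
 \qquad\text{and}\qquad
 \frac1{\beta^2}\sum_{x\in\Z}\int_\R|D(x,t)|\,dt\longrightarrow0.
\]
\item[(b)] Let $d=2$. For all large $\beta$ there are a Gibbs state and constants $c,\gamma'>0$ such that
\[
 \frac1t\int_0^t|C_{0,0}(u)|^2\,du\geq c\,t^{-\gamma'}\qquad(t\geq1),
\]
and $\gamma'\to0$ as $\beta\to\infty$.
\item[(c)] Let $d\geq3$. For all large $\beta$ there is a Gibbs state for which the bound in \emph{(b)} holds with $\gamma'=0$.
\end{enumerate}
\end{theorem}

Taking Fourier transforms in part (a) determines the limit of the dynamic structure factor $\mathcal S(k,\omega):=\sum_x\int e^{-i(kx-\omega t)}C_{x,0}(t)\,dt$. Locally uniformly in $(k,\omega)$,
\[
 \lim_{\beta\to\infty}\frac1{\beta^2}\,\mathcal S\Bigl(\frac k\beta,\frac\omega\beta\Bigr)
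 =\frac{2}{\bigl(\frac14+(k-\omega)^2\bigr)\bigl(\frac14+(k+\omega)^2\bigr)}.
\]
In dimension two our results fall short of \eqref{eq:NF} in two respects: the bounds are averaged in time, and they do not identify the exponent. We also do not prove ergodicity of the flow.

Theorem~\ref{thm:main} rests on an exact symmetry. Adding the same number $v$ to every momentum rotates every spin at time $t$ by the angle $tv$. In equilibrium, the mean momentum of a finite set $\Lambda\subset\Z^d$,
\[
 Z:=\frac1{|\Lambda|}\sum_{x\in\Lambda}p_x(0),
\]
is a centered Gaussian variable of variance $1/(\beta|\Lambda|)$. The next theorem says that $Z$ acts on a spin as an independent angular velocity until the boundary of $\Lambda$ is felt. Here $\dist$ denotes graph distance.

\begin{theorem}\label{thm:frame}
Let $\Lambda\subset\Z^d$ be finite and nonempty. There are continuous real processes $(\varphi_x(t))_{t\in\R}$, $x\in\Lambda$, jointly independent of $Z$, such that
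\[
 \bigl|S_x(t)-e^{itZ}e^{i\varphi_x(t)}\bigr|\leq\pi e^{-3n/4}
\]
whenever $n$ is a positive integer and $\dist(x,\Lambda^c)\geq n\geq4\sqrt d\,|t|$.
\end{theorem}

Shearing long orbits by a symmetry close to the identity is the mechanism used by Marcus \cite{Marcus} to prove mixing of horocycle flows, and by Artiles, Best and Bordignon \cite{ABB} for a horocycle return map. Galilean invariance was used by Narnhofer and Thirring \cite{NT} to obtain mixing properties of quantum systems.

\subsection{Strategy of the proofs}

To follow one spin for a time $t$, we need a set $\Lambda$ of about $t^d$ sites. The angle $tZ$ then has variance of order $t^{2-d}/\beta$. For $d=1$ this gives exponential decay at once. For $d=2$ the variance is bounded, and we must combine many scales, as in the static Mermin--Wagner argument. A Gaussian inequality shows that, each time the frequency resolution is doubled, the spectral mass near a given frequency drops by a fixed factor. These arguments occupy Section~\ref{sec:decay}.

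Section~\ref{sec:frame} proves Theorem~\ref{thm:frame} from a finite-speed estimate. Section~\ref{sec:low} proves Theorem~\ref{thm:low}. For the chain, we compare the motion with the harmonic one up to times of order $\beta$, and Theorem~\ref{thm:main} controls all later times. In higher dimensions, we use the slow motion of the magnetization of a large box.

\section{Preliminaries}

\subsection{The flow}

We lift the angles continuously to $\R$ whenever we subtract them. Let $F_x(\theta):=-\partial H/\partial\theta_x$. Each $V_e'$ vanishes somewhere on $\T$, so $|V_e'|\leq\pi$. Hence
\begin{equation}\label{eq:force}
 |F_x(\theta)|\leq2\pi d,\qquad
 |F_x(\theta)-F_x(\theta')|\leq4d\max_{\dist(x,y)\leq1}|\theta_y-\theta'_y|.
\end{equation}
Writing $\theta_x(t)=\theta_x(0)+tp_x(0)+z_x(t)$, the equations of motion become
\[
 z_x(t)=\int_0^t(t-u)\,F_x\bigl(\theta(0)+up(0)+z(u)\bigr)\,du.
\]
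Every solution satisfies $|z_x(t)|\leq\pi dt^2$. By \eqref{eq:force}, Picard iteration in the supremum norm gives a unique global solution for every initial condition. The solutions define a measurable flow on $(\T\times\R)^{\Z^d}$.

\subsection{Gibbs states}

A probability measure $\mu$ is a \textbf{Gibbs state} if it has the following two properties. First, the momenta are independent $N(0,1/\beta)$ variables, independent of the angles. Second, for each finite $\Lambda$, the conditional density of $(\theta_x)_{x\in\Lambda}$ given the other angles is proportional to $\exp(-\beta\sum V_e)$, where the sum runs over the edges meeting $\Lambda$. Every Gibbs state is invariant under the flow; a proof is included as Lemma~\ref{lem:invariance}. For random variables, $\|\cdot\|$ denotes the norm of $L^2(\mu)$.

\subsection{Spectral measures}

Fix a site $x$. By Bochner's theorem, $C_{x,x}(t)=\int e^{i\lambda t}\,d\sigma(\lambda)$ for a probability measure $\sigma$ on $\R$. Put
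\[
 M(\varepsilon):=\sup_{\omega\in\R}\sigma([\omega-\varepsilon,\omega+\varepsilon]).
\]
We use a standard quantitative form of Wiener's lemma; compare \cite{Strichartz}.

\begin{lemma}\label{lem:wiener}
For $t_0\in\R$ and $t>0$, we have $t^{-1}\int_{t_0}^{t_0+t}|C_{x,x}(u)|^2\,du\leq7M(1/t)$.
\end{lemma}

\begin{proof}
The function $K(v)=(2\sin(v/2)/v)^2$ is at least $9/10$ on $[0,1]$, and $\int K(v)e^{iyv}\,dv=2\pi\max(0,1-|y|)$. The left side is therefore at most
\[
 \frac{10}9\int_\R K(v)|C_{x,x}(t_0+tv)|^2\,dv
 \leq\frac{20\pi}9\,(\sigma\otimes\sigma)\{|\lambda-\lambda'|\leq1/t\}\leq7M(1/t).\qedhere
\]
\end{proof}

\subsection{Two Gaussian inequalities}

The first inequality below is a weak form of the variance bounds of Houdr\'e and Kagan \cite{HK}.

\begin{lemma}\label{lem:gauss}
Let $G$ be a standard Gaussian variable.
\begin{enumerate}
\item[(a)] If $f\in C^2(\R;\mathbb C)$ and $f,f',f''$ are bounded, then
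\[
 \E|f'(G)|^2\leq\E|f(G)|^2+\E|f''(G)|^2.
\]
\item[(b)] Let $R\geq0$ be bounded and measurable, let $s>0$, and put $P(\omega):=\E R(\omega-sG)$. Then
\[
 P(\omega)\leq\frac1s\int_{\omega-s}^{\omega+s}P(y)\,dy.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Integration by parts gives $|\E f'(G)|^2=|\E\,Gf(G)|^2\leq\E|f(G)|^2$. The Gaussian Poincar\'e inequality bounds the variance of $f'(G)$ by $\E|f''(G)|^2$. Adding the two bounds proves (a).

For (b), let $\phi$ be the density of $G$. For $0\leq v\leq1$,
\[
 \phi(g+v)+\phi(g-v)=2e^{-v^2/2}\cosh(gv)\,\phi(g)\geq\phi(g).
\]
Thus $P(\omega)\leq P(\omega+sv)+P(\omega-sv)$, and we integrate over $v\in[0,1]$.
\end{proof}

\section{Decay of correlations}\label{sec:decay}

This section derives Theorem~\ref{thm:main} from Theorem~\ref{thm:frame}. We begin with the chain.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Put $a:=\max(2,\beta^{-1/2})$. Then $\tau=12\beta a$, and $1/\tau\leq a/12$ because $\beta a^2\geq1$. If $a|t|<1$, the claimed bound exceeds $1$ and there is nothing to prove. Otherwise, let $n:=\lceil a|t|\rceil$ and
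\[
 \Lambda:=\{z:|z-x|<n\}\cup\{z:|z-y|<n\},
\]
so that $|\Lambda|\leq4n-2\leq6a|t|$. By invariance, $C_{x,y}(t)=\E[S_x(t/2)\overline{S_y(-t/2)}]$. Since $n\geq2|t|$, Theorem~\ref{thm:frame} applies to both factors. Using the independence of $Z$, we find that $C_{x,y}(t)$ lies within $2\pi e^{-3n/4}$ of
\[
 \E\bigl[e^{itZ}\bigr]\;\E\bigl[e^{i\varphi_x(t/2)-i\varphi_y(-t/2)}\bigr].
\]
Consequently,
\[
 |C_{x,y}(t)|\leq\exp\Bigl(-\frac{t^2}{2\beta|\Lambda|}\Bigr)+2\pi e^{-3a|t|/4}\leq(1+2\pi)e^{-|t|/\tau}.\qedhere
\]
\end{proof}

For the rest of the section, let $d=2$ and fix $x$. Given $L\geq1$ and an integer $n\geq6L$, apply Theorem~\ref{thm:frame} to the box $\Lambda=\{z:|z-x|_\infty<n\}$. Write
\begin{equation}\label{eq:sb}
 Z=sG,\qquad s:=\frac1{(2n-1)\sqrt\beta},\qquad b:=sL,
\end{equation}
where $G$ is a standard Gaussian variable independent of $\varphi_x$. For a bounded function $w$ on $[-1,1]$ and a frequency $\omega\in\R$, define
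\[
 Y_w:=\int_{-1}^1w(t)e^{-i\omega Lt}S_x(Lt)\,dt,\qquad
 \widetilde Y_w:=\int_{-1}^1w(t)e^{i(bG-\omega L)t}e^{i\varphi_x(Lt)}\,dt.
\]
Put $\widehat w(y):=\int_{-1}^1w(t)e^{iyt}\,dt$. The definition of $\sigma$ and Theorem~\ref{thm:frame} give
\begin{equation}\label{eq:window}
 \|Y_w\|^2=\int|\widehat w(L(\lambda-\omega))|^2\,d\sigma(\lambda),
 \qquad
 \Bigl|\|Y_w\|^2-\|\widetilde Y_w\|^2\Bigr|\leq2\pi\Bigl(\int|w|\Bigr)^2e^{-4L}.
\end{equation}

\begin{lemma}\label{lem:holder}
With $\gamma$ as in Theorem~\ref{thm:main}, we have $M(\varepsilon)\leq8\varepsilon^\gamma$ for every $\varepsilon>0$.
\end{lemma}

\begin{proof}
Fix $\omega$ and consider the nonincreasing function
\[
 h(L):=\int\frac{d\sigma(\lambda)}{1+L^2(\lambda-\omega)^2}.
\]
Let $a:=\max(6,\beta^{-1/2})$ and $b_0:=1/(a\sqrt\beta)\leq1$. For $L\geq1$, take $n:=\lceil aL\rceil$. Then $aL\leq2n-1\leq3aL$, so $b_0/3\leq b\leq1$.

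Set $w_j(t):=\frac32t^j$ for $j=1,2,3$. With $\varphi_x$ held fixed, $\widetilde Y_{w_1}$ is a function of $G$ whose first two derivatives are $ib\widetilde Y_{w_2}$ and $-b^2\widetilde Y_{w_3}$. We apply Lemma~\ref{lem:gauss}(a) conditionally on $\varphi_x$, take expectations, and use \eqref{eq:window} and $b\leq1$. This gives
\begin{equation}\label{eq:three}
 b^2\|Y_{w_2}\|^2\leq\|Y_{w_1}\|^2+\|Y_{w_3}\|^2+45e^{-4L}.
\end{equation}

The left side measures spectral mass near $\omega$, whereas $\widehat w_1$ and $\widehat w_3$ vanish at the origin. To use this, put
\[
 \delta(y):=\frac1{1+y^2}-\frac1{1+4y^2}=\frac{3y^2}{(1+y^2)(1+4y^2)}\geq\frac3{10}\min(y^2,y^{-2}).
\]
For $j=1,3$ we have $|\widehat w_j(y)|=3|\int_0^1t^j\sin(yt)\,dt|$. This is at most $|y|$, and it is at most $6/|y|$ by integration by parts. Hence
\begin{equation}\label{eq:odd}
 |\widehat w_j(y)|^2\leq120\,\delta(y)\qquad(j=1,3).
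\end{equation}
We also have
\begin{equation}\label{eq:even}
 \frac1{1+4y^2}\leq|\widehat w_2(y)|^2+2\delta(y).
\end{equation}
Indeed, for $|y|\leq1$ we have $\widehat w_2(y)=3\int_0^1t^2\cos(yt)\,dt\geq1-\frac3{10}y^2$, so the right side is at least $1$. For $|y|\geq1$, the left side is at most $\delta(y)$.

Substitute $y=L(\lambda-\omega)$ and integrate against $\sigma$. The integral of $\delta$ is $h(L)-h(2L)$, so \eqref{eq:three}, \eqref{eq:odd} and \eqref{eq:even} yield
\[
 b^2h(2L)\leq242\bigl(h(L)-h(2L)\bigr)+45e^{-4L}.
\]
Since $b^2/242\geq\min(1,1/(36\beta))/2178\geq\gamma$ and $1+\gamma\geq2^\gamma$, it follows that
\[
 h(2L)\leq2^{-\gamma}h(L)+e^{-4L}.
\]
Starting from $h(1)\leq1$, we obtain, for every integer $m\geq0$,
\[
 2^{m\gamma}h(2^m)\leq1+\sum_{j\geq0}2^{j+1}e^{-4\cdot2^j}\leq2.
\]
By monotonicity, $h(L)\leq4L^{-\gamma}$ for all $L\geq1$. Finally, $\sigma([\omega-1/L,\omega+1/L])\leq2h(L)$. This proves the lemma for $\varepsilon\leq1$, and it is trivial for $\varepsilon>1$.
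\end{proof}

At high temperature $b$ can be taken large, and the exponent approaches $1$.

\begin{lemma}\label{lem:hot}
For each $\alpha\in(0,1)$ there are $A,\beta_\alpha>0$ such that $M(\varepsilon)\leq A\varepsilon^\alpha$ for all $\varepsilon>0$ and $\beta\leq\beta_\alpha$.
\end{lemma}

\begin{proof}
For $L\geq1$, take $n:=\lceil6L\rceil$, so that $11L\leq2n-1\leq13L$. With $B:=1/(13\sqrt\beta)$, we then have $B\leq b\leq2B$. Let $w=1/2$, so that $\widehat w(y)=(\sin y)/y$, and write $P(\omega):=\|Y_w\|^2$.

As a function of $\omega$, the quantity $\|\widetilde Y_w\|^2$ has the form $\E R(\omega-sG)$ with $R\geq0$. Lemma~\ref{lem:gauss}(b) and \eqref{eq:window} therefore give
\[
 P(\omega)\leq\frac1s\int_{\omega-s}^{\omega+s}P(y)\,dy+6\pi e^{-4L}.
\]
By Tonelli's theorem, the integral equals
\[
 \int_\R|\widehat w(Lv)|^2\,\sigma([\omega+v-s,\omega+v+s])\,dv\leq\frac\pi L\,M(s).
\]
Since $|\widehat w|^2\geq0.7$ on $[-1,1]$, we conclude that, for $\varepsilon=1/L\leq1$,
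\begin{equation}\label{eq:hot}
 M(\varepsilon)\leq\frac5B\,M(2B\varepsilon)+27e^{-4/\varepsilon}.
\end{equation}
Choose $\beta_\alpha$ so that $B\geq1$ and $5(2B)^\alpha/B\leq1/2$ whenever $\beta\leq\beta_\alpha$. For $\varepsilon_0>0$, the number $N:=\sup_{\varepsilon\geq\varepsilon_0}\varepsilon^{-\alpha}M(\varepsilon)$ is finite. We have $27\varepsilon^{-\alpha}e^{-4/\varepsilon}\leq1$ for $\varepsilon\leq1$, so \eqref{eq:hot} gives $N\leq N/2+1$. Thus $N\leq2$ for every $\varepsilon_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Insert the bounds of Lemmas~\ref{lem:holder} and~\ref{lem:hot} into Lemma~\ref{lem:wiener}.
\end{proof}

\section{Rotating frames}\label{sec:frame}

We need the following finite-speed estimate. It is proved by the usual iteration; see \cite{MPPT}. The forces are bounded and Lipschitz, so the estimate holds for every initial condition, however large the momenta are.

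\begin{proposition}\label{prop:speed}
Let $\theta$ solve the infinite system, and let $\Lambda$ be finite. Let $(\theta'_x)_{x\in\Lambda}$ be $C^2$ functions with the same initial positions and velocities as $\theta$ on $\Lambda$. Suppose that $|\ddot\theta'_x|\leq2\pi d$ for all $x\in\Lambda$, and that $\ddot\theta'_x=F_x(\theta')$ when $\dist(x,\Lambda^c)\geq2$. If $n$ is a positive integer and $\dist(x,\Lambda^c)\geq n\geq4\sqrt d\,|t|$, then
\[
 |\theta_x(t)-\theta'_x(t)|\leq\pi e^{-3n/4},\qquad
 |\dot\theta_x(t)-\dot\theta'_x(t)|\leq8\pi\sqrt d\,e^{-3n/4}.
\]
\end{proposition}

\begin{proof}
By time reversal we may assume that $t\geq0$. Put $\kappa:=2\sqrt d$. Let $u_n(t)$ and $v_n(t)$ be the largest values of $|\theta_x(t)-\theta'_x(t)|$ and $|\dot\theta_x(t)-\dot\theta'_x(t)|$ over the sites with $\dist(x,\Lambda^c)\geq n$. The two accelerations differ by at most $\pi\kappa^2$, so $v_1(t)\leq\pi\kappa^2t$. By \eqref{eq:force},
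\[
 u_n(t)\leq\int_0^tv_n,\qquad v_{n+1}(t)\leq\kappa^2\int_0^tu_n.
\]
Induction gives
\[
 u_n(t)\leq\pi\frac{(\kappa t)^{2n}}{(2n)!},\qquad
 v_n(t)\leq\pi\kappa\frac{(\kappa t)^{2n-1}}{(2n-1)!}.
\]
For $\kappa t\leq n/2$, these are at most $\pi$ and $4\pi\kappa$ times $(n/2)^{2n}/(2n)!$, respectively. Since $(2n)!\geq(2n/e)^{2n}$, this last quantity is at most $(e/4)^{2n}\leq e^{-3n/4}$.
\end{proof}

\begin{lemma}\label{lem:invariance}
Every Gibbs state is invariant under the flow.
\end{lemma}

\begin{proof}
Freeze all coordinates outside a finite set $\Lambda$, and evolve those in $\Lambda$ by Hamilton's equations. This flow preserves Lebesgue measure and the energy in $\Lambda$, boundary edges included. It therefore preserves the conditional Gibbs distributions, and hence $\mu$. By Proposition~\ref{prop:speed}, it converges coordinatewise to the infinite flow as $\Lambda\uparrow\Z^d$. Dominated convergence, applied to bounded continuous functions of finitely many coordinates, finishes the proof.
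\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frame}]
Delete the edges joining $\Lambda$ to $\Lambda^c$. Let $\theta^\Lambda$ solve the resulting finite system with initial data $(\theta_x(0),p_x(0))_{x\in\Lambda}$. Let $\varphi$ solve the same system with initial data $(\theta_x(0),p_x(0)-Z)_{x\in\Lambda}$. The remaining forces depend only on differences of angles within $\Lambda$, so uniqueness gives
\begin{equation}\label{eq:boost}
 \theta^\Lambda_x(t)=tZ+\varphi_x(t).
\end{equation}
The Gaussian variable $Z$ is uncorrelated with each $p_x(0)-Z$, and the momenta are independent of the angles. Thus $Z$ is independent of the initial data of $\varphi$, and so of $\varphi$. Proposition~\ref{prop:speed}, applied with $\theta'=\theta^\Lambda$, gives the stated bound.
\end{proof}

\section{The XY model at low temperature}\label{sec:low}

Throughout this section $V_e=-\cos$. The main step for the chain is the following proposition. Its proof uses the invariance of $\mu$ to estimate the nonlinear terms at all times by their static size, as in \cite{MBC}.

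\begin{proposition}\label{prop:harmonic}
Let $d=1$ and fix $K>0$. Then $D(x,t)\to0$ as $\beta\to\infty$, uniformly for $|x|,|t|\leq K\beta$.
\end{proposition}

For $d=1$ the Gibbs state is unique. The differences $r_y:=\theta_{y+1}(0)-\theta_y(0)$, taken in $(-\pi,\pi]$, are independent with density proportional to $e^{\beta\cos r}$. For $\beta\geq1$, Laplace's method gives
\begin{equation}\label{eq:laplace}
 \E r_y^4\leq A\beta^{-2},\quad\E r_y^6\leq A\beta^{-3},\quad
 \mu(|r_y|>1)\leq Ae^{-c\beta},\quad0\leq\E e^{ir_y}\leq e^{-c/\beta},
\end{equation}
and $\beta\,\E r_y^2\to1$ as $\beta\to\infty$. In our treatment of the chain, $A$ and $c$ denote positive absolute constants that may change from line to line. We write $\nabla g_y:=g_{y+1}-g_y$, and we lift the initial angles so that $\nabla\theta_y(0)=r_y$.

\begin{proof}[Proof of Proposition~\ref{prop:harmonic}]
Reversing the momenta shows that $C_{x,0}(-t)=C_{x,0}(t)$, so assume that $t\geq0$. Let $g$ solve $\ddot g_y=g_{y+1}-2g_y+g_{y-1}$ with $g_y(0)=0$ and $\dot g_y(0)=\mathbf 1_{\{y=x\}}$. Thus
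\begin{equation}\label{eq:g}
 \sum_yg_y(u)e^{-iky}=e^{-ikx}\,\frac{\sin(\Omega_ku)}{\Omega_k},\qquad\Omega_k:=2\sin(k/2).
\end{equation}
The right side is a periodic entire function of $k$, so $g$ and its time derivatives decay exponentially in $y$. The transform of $\nabla g(u)$ is $ie^{-ikx}e^{ik/2}\sin(\Omega_ku)$. By Parseval's identity, $\nabla g(u)$ has $\ell^2$ norm at most $1$, and $(y-x)\nabla g_y(u)$ has $\ell^2$ norm at most $1+u$. Hence, by Cauchy--Schwarz,
\begin{equation}\label{eq:gnorm}
 \|\nabla g(u)\|_{\ell^2}\leq1,\qquad\|\nabla g(u)\|_{\ell^1}\leq A(1+u)\qquad(u\geq0).
\end{equation}

For $0\leq u\leq t$, put
\[
 Q(u):=\sum_y\bigl(\dot g_y(t-u)\,\theta_y(u)+g_y(t-u)\,p_y(u)\bigr).
\]
Almost surely $\theta_y$ and $p_y$ grow at most linearly in $y$, so we may differentiate termwise. We have $Q(t)=\theta_x(t)$ and $\dot p_y=\sin\nabla\theta_y-\sin\nabla\theta_{y-1}$. Summation by parts gives
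\[
 Q'(u)=\sum_y\nabla g_y(t-u)\bigl(\nabla\theta_y(u)-\sin\nabla\theta_y(u)\bigr).
\]
Fix a smooth, odd, $2\pi$-periodic function $\psi$ with $\psi(r)=r$ on $[-1,1]$. We split the last factor by adding and subtracting $\psi(\nabla\theta_y(u))$.

By invariance, for each $u$ the variables $(\psi-\sin)(\nabla\theta_y(u))$ are independent and centered. Their $L^2$ norms are at most $A\beta^{-3/2}$ by \eqref{eq:laplace}. The other part, $\nabla\theta_y-\psi(\nabla\theta_y)$, vanishes at time $0$ unless $|r_y|>1$. Its time derivative is $(1-\psi'(\nabla\theta_y))\nabla p_y$, which is stationary and has $L^1$ norm at most $Ae^{-c\beta}$. Together with \eqref{eq:gnorm}, these facts give
\begin{equation}\label{eq:duhamel}
 \E|\theta_x(t)-Q(0)|\leq At\beta^{-3/2}+A(1+t)^3e^{-c\beta}.
\end{equation}
This tends to zero uniformly for $t\leq K\beta$.

It remains to find the law of $Q(0)-\theta_0(0)$. Put $a_y:=\sum_{z>y}(\dot g_z(t)-\mathbf 1_{\{z=0\}})$. Since $\sum_z\dot g_z(t)=1$, this sequence decays exponentially in both directions, and
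\[
 Q(0)-\theta_0(0)=\sum_ya_yr_y+\sum_yg_y(t)p_y(0).
\]
All the summands are independent. By \eqref{eq:g} and Parseval's identity,
\[
 W:=\sum_y\bigl(a_y^2+g_y(t)^2\bigr)=\frac1\pi\int_{-\pi}^\pi\frac{1-\cos(kx)\cos(\Omega_kt)}{\Omega_k^2}\,dk.
\]
By compactness, it suffices to consider sequences with $\beta\to\infty$, $x/\beta\to\xi$ and $t/\beta\to\zeta$. After the substitution $k=q/\beta$, the integrand for $W/\beta$ is bounded by $A\min(K^2,q^{-2})$. Dominated convergence gives
\[
 \frac W\beta\longrightarrow\frac1\pi\int_\R\frac{1-\cos(q\xi)\cos(q\zeta)}{q^2}\,dq
 =\frac{|\xi+\zeta|+|\xi-\zeta|}2=\max(|\xi|,|\zeta|).
\]
Next, $\|\nabla a\|_{\ell^2}\leq\|\dot g(t)\|_{\ell^2}+1\leq2$, so $\sup_ya_y^2\leq2\|a\|_{\ell^2}\|\nabla a\|_{\ell^2}\leq4\sqrt W$. Taylor's formula and the symmetry of $r_y$ now give
\[
 \sum_y\Bigl|\E e^{ia_yr_y}-e^{-a_y^2/(2\beta)}\Bigr|
 \leq\bigl|\beta\,\E r_0^2-1\bigr|\frac W{2\beta}+\frac{AW^{3/2}}{\beta^2}\longrightarrow0.
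\]
The momenta are exactly Gaussian, so $\E e^{i(Q(0)-\theta_0(0))}=e^{-W/(2\beta)}+o(1)$. With \eqref{eq:duhamel}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}(a)]
We claim that, for $\beta\geq1$,
\begin{equation}\label{eq:spacetime}
 |C_{x,0}(t)|\leq Ae^{-c(|x|+|t|)/\beta}.
\end{equation}
For $|x|\leq8|t|+2$, this follows from Theorem~\ref{thm:main}(a). Otherwise, by reflection, assume that $x>8|t|+2$. Let $n:=\lfloor x/2\rfloor\geq4|t|$, let $\Lambda:=\{z:|z-x|<n\}$, and let $l\geq x/2$ be the left endpoint of $\Lambda$. With $\theta^\Lambda$ as in \eqref{eq:boost}, the angle $\theta_x^\Lambda(t)-\theta_l(0)$ depends only on the momenta and on $(r_y)_{y\geq l}$. It is therefore independent of $\theta_l(0)-\theta_0(0)=r_0+\dots+r_{l-1}$. Proposition~\ref{prop:speed} and \eqref{eq:laplace} give
\[
 |C_{x,0}(t)|\leq e^{-cl/\beta}+\pi e^{-3n/4},
\]
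which proves \eqref{eq:spacetime}.

By \eqref{eq:spacetime}, the region $\max(|x|,|t|)>K\beta$ contributes an arbitrarily small amount to both quantities in the theorem when $K$ is large, uniformly in $\beta\geq1$. Proposition~\ref{prop:harmonic} handles the remaining region.
\end{proof}

The lower bounds follow from a comparison with the static magnetization $m_\Lambda:=|\Lambda|^{-1}\sum_{x\in\Lambda}S_x$.

\begin{lemma}\label{lem:slow}
Let $\mu$ be a translation-invariant Gibbs state of the XY model on $\Z^d$. For every finite nonempty $\Lambda$ and every $t>0$,
\[
 \Bigl(\frac4t\int_0^t|C_{0,0}(u)|^2\,du\Bigr)^{1/4}\geq\|m_\Lambda\|-\frac t{2\sqrt{\beta|\Lambda|}}.
\]
\end{lemma}

\begin{proof}
Write $\langle f\rangle_t:=t^{-1}\int_0^tf(u)\,du$. The derivative $\dot m_\Lambda=i|\Lambda|^{-1}\sum_{x\in\Lambda}p_xS_x$ has norm $(\beta|\Lambda|)^{-1/2}$ at every time. Hence $\|\langle m_\Lambda\rangle_t\|$ is at least the right side of the claimed inequality. Translation invariance and the triangle inequality give $\|\langle m_\Lambda\rangle_t\|\leq\|\langle S_0\rangle_t\|$. Finally,
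\[
 \|\langle S_0\rangle_t\|^2\leq\frac2t\int_0^t|C_{0,0}(u)|\,du\leq\Bigl(\frac4t\int_0^t|C_{0,0}(u)|^2\,du\Bigr)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}(b) and (c)]
Let $d=2$. Fr\"ohlich and Spencer \cite{FS} proved that, for large $\beta$, there is a translation-invariant Gibbs state with
\[
 \E\cos(\theta_x-\theta_0)\geq c_0(1+|x|)^{-\eta},
\]
where $c_0=c_0(\beta)>0$, $\eta=\eta(\beta)>0$, and $\eta\to0$ as $\beta\to\infty$. Take $\beta$ large enough that $\eta\leq1$. For a box $\Lambda$ with $N^2$ sites, we get $\|m_\Lambda\|\geq c_1N^{-\eta/2}$ with $c_1=c_1(\beta)>0$. Choose
\[
 N:=\Bigl\lceil\bigl(t/(c_1\sqrt\beta)\bigr)^{2/(2-\eta)}\Bigr\rceil.
\]
The right side in Lemma~\ref{lem:slow} is then at least $c_1N^{-\eta/2}/2$. This proves (b) with $\gamma'=4\eta/(2-\eta)$.

For $d\geq3$ and large $\beta$, Fr\"ohlich, Simon and Spencer \cite{FSS} proved that there is a translation-invariant Gibbs state in which $\|m_\Lambda\|$ stays bounded away from zero as the box $\Lambda$ grows. Letting $\Lambda\uparrow\Z^d$ in Lemma~\ref{lem:slow}, with $t$ fixed, proves (c).
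\end{proof}

\begin{remark}
The upper bounds are not special to single spins. Let $\chi=\exp\bigl(i\sum_x(j_x\theta_x+\xi_xp_x)\bigr)$, where the sum is finite, $j_x\in\Z$, $\xi_x\in\R$, and the charge $j=\sum_xj_x$ is nonzero. By Proposition~\ref{prop:speed} and \eqref{eq:boost}, $\chi(t)$ is exponentially close to $e^{iZ\sum\xi_x}e^{ijtZ}$ times a unimodular process independent of $Z$. The first factor does not depend on $t$ and cancels in every second moment. Section~\ref{sec:decay} therefore applies with $jZ$ in place of $Z$, with constants depending on $\chi$. It follows that every function in the closed linear span of these characters has an absolutely continuous spectral measure when $d=1$, and an atomless one when $d=2$. The argument gives no information about observables of charge zero, such as the energy density.
\end{remark}

\end{document}
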